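# The holomorphic anomaly equations for Kodaira–Spencer gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Feynman integrals of Kodaira–Spencer gravity on a compact Calabi–Yau threefold with $H^1(\mathcal O)=0$ satisfy the holomorphic anomaly equations of Bershadsky–Cecotti–Ooguri–Vafa (BCOV) in every genus $g\ge2$. The genus-one term is BCOV's analytic torsion. The proof uses the one-sided Getzler rescaling of Wang and Yan to reduce every short-distance anomaly to a flat four-point function, which vanishes by invariant theory.

## 1. Introduction

### 1.1. The amplitudes

Let $X$ be a compact connected complex threefold with a holomorphic volume form $\Omega$ and a Ricci-flat Kähler metric. Put $A^{p,q}=\Omega^{0,q}(X,\Lambda^pT_X)$. The algebra $A$ acts on differential forms: vectors act by contraction, and $(0,1)$-forms by wedge product. The map $a\mapsto a\lrcorner\Omega$ identifies $A^{p,q}$ with $\Omega^{3-p,q}$. We use it to transport $\partial$, $\bar\partial$, $\bar\partial^*$ and $\Delta=[\bar\partial,\bar\partial^*]$ to $A$. All commutators are graded. Set
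$$\operatorname{Tr}a=\int_X(a\lrcorner\Omega)\wedge\Omega,\qquad R_t=\partial\bar\partial^*e^{-t\Delta}.$$
Kernels are taken with respect to $\operatorname{Tr}$, so that $(R_ta)(x)=\operatorname{Tr}_y R_t(x,y)a(y)$.

For $2g-2+n>0$, let $\mathcal G_{g,n}$ be the set of connected trivalent graphs with first Betti number $g$ and $n$ labelled legs. Loops and multiple edges are allowed. Such a graph has $V=2g-2+n$ vertices and $E=3g-3+n$ edges. For even $a_1,\dots,a_n\in A$ define
$$w_\Gamma=\operatorname{Tr}^{\otimes V}\Big[\prod_eR_{t_e}(x_{e^+},x_{e^-})\prod_la_l(x_{v(l)})\Big],\qquad F_{g,n}=\sum_{\Gamma\in\mathcal G_{g,n}}\frac1{|\operatorname{Aut}\Gamma|}\int_{(0,\infty)^E}w_\Gamma\,dt .$$
Here $e^\pm$ are the ends of $e$, and $v(l)$ is the vertex carrying leg $l$. The integrals converge absolutely (§3).

Using harmonic representatives, we regard $F_{g,n}$ as a symmetric form on $H^1(X,T_X)$. It is homogeneous of degree $2-2g$ in $\Omega$. Put $F_g=F_{g,0}$ for $g\ge2$. By [WY2, Theorem 1.1], heat-kernel and Cauchy principal value renormalization agree, so this is the invariant $F_g^{\mathrm{BCOV}}$ of [WY1]. In genus one we take BCOV's torsion,
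$$F_1=-\tfrac12\sum_{p,q}(-1)^{p+q}pq\,\log{\det}'\big(\Delta|_{\Omega^{p,q}}\big).$$

Suppose now that $H^1(X,\mathcal O)=0$, so that also $h^{2,0}=0$. Let $\mathcal M$ be the Kuranishi space of $X$, which is smooth by the Bogomolov–Tian–Todorov theorem. Give the fibres their Ricci-flat metrics in a constant Kähler class, and let $\Omega$ vary holomorphically. Write $\nabla^{\rm GM}$ for the Gauss–Manin connection.

We identify the $i$-th coordinate vector on $\mathcal M$ with the harmonic element $e_i\in A^{1,1}$ such that $[e_i\lrcorner\Omega]=(\nabla^{\rm GM}_i\Omega)^{2,1}$. The tensors of special geometry are
$$e^{-\mathcal K}=i\!\int\Omega\wedge\bar\Omega,\qquad G_{i\bar j}=\partial_i\partial_{\bar j}\mathcal K,\qquad C_{ijk}=-\!\int\Omega\wedge\nabla^{\rm GM}_i\nabla^{\rm GM}_j\nabla^{\rm GM}_k\Omega,$$
$$\bar C_{\bar i}^{\,jk}=e^{2\mathcal K}G^{j\bar l}G^{k\bar m}\,\overline{C_{ilm}} .$$
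Let $D$ be the $(1,0)$-part of the connection obtained by projecting $\nabla^{\rm GM}$ to $H^{3,0}$ and to $H^{2,1}$. On $T\mathcal M=\operatorname{Hom}(H^{3,0},H^{2,1})$ it gives the Weil–Petersson connection.

**Theorem.**

**(A)** *The forms $F_{g,n}$ on $H^1(X,T_X)$ do not depend on the Ricci-flat metric.*

*If $H^1(X,\mathcal O)=0$, the $F_{g,n}$ are smooth on $\mathcal M$, and the following hold.*

**(B)** *$DF_1=F_{1,1}$, and $DF_{g,n}=F_{g,n+1}$ whenever $2g-2+n>0$.*

**(C)** *For every $g\ge2$,*
$$\partial_{\bar i}F_g=\frac12\,\bar C_{\bar i}^{\,jk}\Big(D_jD_kF_{g-1}+\sum_{r=1}^{g-1}D_jF_r\,D_kF_{g-r}\Big).$$

### 1.2. Previous results, and what is new

BCOV derived (C) by a worldsheet argument and proposed that the $F_g$ are the vacuum amplitudes of Kodaira–Spencer gravity [BCOV]. The best rigorous results I know of are the following.

- The torsion $F_1$ and its anomaly equation are treated by Fang–Lu–Yoshikawa [FLY].
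- Costello and Li formulated the quantum theory [CL]. For elliptic curves, its quantization and holomorphic anomaly are known [Li].
- Wang and Yan defined the graph integrals on a fixed manifold and stated (A) for $F_g$ as a conjecture [WY1]. They then proved convergence in the heat-kernel scheme and expressed gauge anomalies as boundary integrals [WY2].
- Li and Wang have announced a solution of the quantum master equation on any fixed compact Calabi–Yau manifold, with detailed proofs to follow [LW]. Their announcement includes (A). It does not treat variation of the complex structure.
- Shen and Tu proved the anomaly equations for categorical enumerative invariants [ST]. Those invariants are defined differently and are not known to equal the Feynman integrals. Their comparison with the torsion $F_1$ is left open in [ST].
- For the Gromov–Witten invariants of the quintic, the equations were proved in [CGL, GJR].

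Parts (B) and (C) are the new results. They establish BCOV's equations for the Feynman integrals themselves, with no counterterms. The argument also gives a complete proof of (A) that does not use [LW]. It does not determine the holomorphic ambiguity of $F_g$ or prove mirror symmetry.

### 1.3. Method

The key idea of [WY1] is a version of Getzler's rescaling [Ge] that scales $\bar z-\bar w$, its differential, and the heat time, while leaving the holomorphic variables fixed. There it gives convergence. We apply it in families and identify the limit exactly: it is the flat theory with extra legs carrying curvature (§3).

The curvature legs are Kapranov's tensors [Ka], which also enter the interaction of [LW]. In dimension three the resulting anomalies have exactly four legs, and this forces them to vanish (§4). Stokes' theorem, used as in [AS, W], then leaves only a long-time boundary term, which is the right side of (C).

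## 2. Operators in a family

Let $\mathcal X\to S$ be a holomorphic family over a disc with coordinate $s$. Fix a holomorphic relative volume form $\Omega$ and a smooth family $h$ of Ricci-flat Kähler metrics on the fibres. The Kähler class may vary.

Holomorphic coordinates $(z,s)$ with $\Omega=dz^1dz^2dz^3$ are called *volume coordinates*. Scaling a metric only rescales the times $t_e$, so it does not change $F_{g,n}$. In §§2–5 we therefore assume $\det(h_{i\bar j})=1$ in volume coordinates.

Let $\mathcal A=\Omega^{0,*}(\mathcal X,\Lambda T_{\mathcal X/S})$. Locally its elements are functions of $z,\bar z,s,\bar s$ and of the odd variables
$$\theta_i=\partial/\partial z^i,\qquad\nu^j=d\bar z^j,\qquad\eta=d\bar s.$$
Fibre integration $\operatorname{Tr}:\mathcal A\to\Omega^{0,*}(S)$ is a constant times the Berezin integral over $z,\bar z,\theta,\nu$. It is even.

Write $\iota_j=\partial/\partial\nu^j$ and $v^j=h^{i\bar j}\theta_i$. Define
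$$Q=\nu^j\partial_{\bar j}+\eta\,\partial_{\bar s},\qquad\partial=\partial_i\partial_{\theta_i},\qquad\Lambda=\iota_jv^j,\qquad B=[\partial,\Lambda],\qquad H=[Q,B].$$
These operators are globally defined. Modulo $\eta$ we have $Q=\bar\partial$, $B=\bar\partial^*$ and $H=\Delta$, by the Kähler identities.

For $c\in\mathcal A$ put $L_c=[\partial,c]$. If $c$ is a divergence-free vector field, $L_c$ is its Lie derivative in the variables $(z,\theta)$. Directly from the definitions,
$$B=-\iota_jL_{v^j},\qquad H=-\partial_{\bar j}L_{v^j}-\iota_jL_{Qv^j}.\tag{1}$$
Thus $H$ acts fibrewise as a generalized Laplacian.

The frame $v^j$ is dual to the forms $h_{i\bar j}dz^i$. These forms are $\partial$-closed and their product is $\Omega$. Hence, with $\bar z$ as a parameter, the $v^j$ commute and are divergence-free. It follows that
$$Q^2=\partial^2=B^2=[\partial,Q]=[\partial,B]=0,$$
and that $H$ commutes with $Q$, $\partial$ and $B$.

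For the pairing $\operatorname{Tr}(ab)$, integration by parts shows that $\partial$, $B$ and $H$ are graded symmetric. Therefore the operators
$$K_t=\partial e^{-tH},\qquad R_t=\partial Be^{-tH}$$
have symmetric kernels. The kernel $K_t$ is odd and $R_t$ is even. They satisfy
$$\partial_tK_t=[Q,R_t].\tag{2}$$

Call a smooth $\mathcal A$-valued function of several points of a fibre *admissible* if, in each variable, it is killed by $\partial$ and has no component of $\theta$-degree $3$. The kernel $R_t(x,y)$ is admissible.

**Lemma 1 (long times).** *As $t\to\infty$, we have $R_t\to0$ and $K_t\to\eta\kappa$, exponentially fast with all derivatives. The operator $\kappa$ vanishes on the orthogonal complement of the harmonic forms. On harmonic forms it is the component $H^{p,q}\to H^{p+1,q-1}$ of $\nabla^{\rm GM}_{\bar s}$.*

*Proof.* Since $\eta^2=0$, the operator $H$ has the same spectrum as $\Delta$. Let $\Pi$ be its Riesz projection at $0$. The dimension of $\ker\Delta$ is constant. So $\Pi$ is smooth in $s$, and $e^{-tH}(1-\Pi)$ decays exponentially with all derivatives.

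Each of $Q,B,\partial$ commutes with $\Pi$, anticommutes with $\eta$, and vanishes on $\operatorname{Im}\Pi$ modulo $\eta$. A product of any two of them therefore vanishes on $\operatorname{Im}\Pi$. Hence $H\Pi=0$ and $\partial B\Pi=0$. Also $\partial\Pi=\eta\kappa$, where $\kappa$ acts on harmonic forms.

Let $a=\Pi a$ be bihomogeneous. Then $Qa=\eta c$ and $\partial a=\eta\kappa a$, where $c$ and $\kappa a$ are harmonic modulo $\eta$. On $\mathcal X$ we get
$$d(a\lrcorner\Omega)\equiv d\bar s\wedge\big((c+\kappa a)\lrcorner\Omega\big)\pmod{ds}.$$
So $\nabla^{\rm GM}_{\bar s}[a\lrcorner\Omega]=[(c+\kappa a)\lrcorner\Omega]$. The first summand has the Hodge type of $a\lrcorner\Omega$. The second has that type shifted by $(1,-1)$. ∎

**Lemma 2 (insertions).** *Let $B_0$ be odd with $B_0^2=[\partial,B_0]=0$, and let the Laplacian $H_0$ commute with $\partial$ and $B_0$. Put $K^0_t=\partial e^{-tH_0}$ and $R^0_t=\partial B_0e^{-tH_0}$. For even $c$, put $H_c=H_0+[L_c,B_0]$. Then the term of order $k$ in the Volterra series of $\partial B_0e^{-tH_c}$ is*
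$$\int_{t_0+\dots+t_k=t}R^0_{t_0}\,c\,R^0_{t_1}\,c\cdots c\,R^0_{t_k}.$$
*The corresponding term of $\partial e^{-tH_c}$ is the sum of the $k+1$ expressions obtained by replacing one $R^0$ by $K^0$.*

*Proof.* Each insertion in the Volterra series is $-L_cB_0-B_0L_c$. The heat operators commute with $\partial$ and $B_0$, so we omit them from the notation. Since $B_0^2=0$, only the words $(-B_0L_c)^i(-L_cB_0)^{k-i}$ survive.

Apply $\partial$ on the left. Use $\partial(-L_c)=\partial c\,\partial$ and $\partial B_0(-L_c)=\partial B_0c\,\partial$ repeatedly. The result is
$$(\partial B_0c)^i\,\partial\,(c\,\partial B_0)^{k-i}.$$
If we apply $\partial B_0$ instead, only $i=0$ survives, and it gives $\partial B_0(c\,\partial B_0)^k$. ∎

## 3. Short times

Let $\gamma$ be any graph with $V$ vertices and $E$ ordered edges. Let $\Phi$ be a smooth $\mathcal A$-valued function of the vertex positions. Define a differential form on $(0,\infty)^E$ by
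$$W_\gamma(\Phi)=\operatorname{Tr}^{\otimes V}\Big[\prod_e(K_{t_e}+dt_eR_{t_e})(x_{e^+},x_{e^-})\;\Phi\Big].$$
Its top component is $w\,dt_1\cdots dt_E$, where $w$ has $R$ on every edge. Let $j_e$ be obtained from $w$ by replacing $R_{t_e}$ with $K_{t_e}$. Up to an overall sign, the component of degree $E-1$ is the flux form of the vector field $j=\sum_ej_e\,\partial/\partial t_e$.

### 3.1. Poles of finite order

Blow up all the corners of $[0,\infty)^E$ in the coordinates $\sqrt{t_e}$, deepest first. This gives a manifold with corners $\Sigma_\gamma$. Each ordering $e_1,\dots,e_E$ of the edges gives a chart
$$\sqrt{t_{e_k}}=r_kr_{k+1}\cdots r_E,\qquad r\in[0,\infty)^E,$$
and these charts cover $\Sigma_\gamma$.

The boundary faces correspond to nonempty sets $I$ of edges. The face of $I$ is reached by scaling the $t_e$, $e\in I$, to zero together. Its interior is $\big((0,\infty)^I/\mathbb R_+\big)\times(0,\infty)^{E-|I|}$.

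**Lemma 3.** *In each chart, $(r_1\cdots r_E)^NW_\gamma(\Phi)$ is smooth for some $N$ independent of $\Phi$. It depends continuously on $\Phi$ and smoothly on parameters. The same holds if one vertex is left unintegrated.*

*Proof.* By the heat kernel expansion [BGV, Chapter 2] and Borel's lemma, each edge kernel is a sum of two terms. The first is smooth up to $t=0$. The second is $t^{-m}e^{-\rho^2/t}b$, where $\rho$ is a constant multiple of the distance, and $b$ is smooth up to $t=0$ and supported near the diagonal. Expand the product, and absorb the terms of the first kind into $\Phi$.

Scan the remaining edges in the order of the chart, keeping an edge if it closes no cycle. This produces a forest. The ends of each discarded edge are joined by a path of earlier forest edges.

After a partition of unity, take as integration variables one vertex in each tree and the coordinate differences $\sqrt{t_e}\,\xi_e$ along the forest edges. For every remaining edge $e$, the coordinate difference divided by $\sqrt{t_e}$ is then linear in $\xi$, with coefficients that are monomials in $r$.

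Hence $\sum\rho_e^2/t_e$ is smooth in $(r,\xi)$. On the support of the integrand it is at least $c|\xi|^2$, and its derivatives grow polynomially in $\xi$. Apart from the factors $t_e^{-m}$, the integral is therefore smooth in $r$. ∎

### 3.2. The one-sided rescaling

Let $\gamma$ be connected. Choose a root vertex and fix it at a point $x$ of a fibre.

Choose volume coordinates centred at $x$ with $h_{i\bar j}(0)=\delta_{ij}$. The metric on this fibre is real analytic [DK], so we may set $\bar z=0$ in its Taylor series. The forms $h_{i\bar j}(z,0)dz^i$ are closed and their product is $\Omega$. Taking their primitives as new volume coordinates, we obtain
$$h_{i\bar j}(z,0)=\delta_{ij}.$$
In these coordinates the Christoffel symbols $\Gamma^k_{ij}$ vanish on $\bar z=0$.

Let $\nu_0$ denote the variables $\nu$ at the root, and write $\nu=\nu_0+\psi$ elsewhere. Treat $\nu_0$ and $\eta$ as odd constants. Following [WY1], assign weights
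$$\operatorname{wt}\bar z=\operatorname{wt}\psi=\operatorname{wt}t=\operatorname{wt}dt=1,\qquad\operatorname{wt}z=\operatorname{wt}\theta=0.$$
For a function $f$, let $f_x$ be the weight-zero part of its Taylor series, obtained by setting $\bar z=\psi=0$.

We have $(v^j)_x=\theta_j$. Put $u^j=(Qv^j)_x$. Apply $Q$ to the commutation relations of the $v^j$ and to $\det(h^{i\bar j})=1$. This gives $\partial_ju^k=\partial_ku^j$ and $\sum_j\partial_{\theta_j}u^j=0$. Hence there is a formal vector field $\beta_x=\beta^k(z)\theta_k$, with odd coefficients, such that
$$u^j=\partial_j\beta_x,\qquad\partial\beta_x=0.$$
By (1), the operators $B$ and $H$ have weight at least $-1$. Their parts of weight $-1$ are
$$B_0=-\iota_j\partial_j,\qquad H_\beta=\Box-\iota_jL_{\partial_j\beta}=\Box+[L_\beta,B_0],\tag{3}$$
where $\beta=\beta_x$ and $\Box=-\sum\partial_j\partial_{\bar j}$.

These data have a tensorial meaning. Let $\nabla$ be the fibrewise $(1,0)$ Chern connection, with $\nabla\nu=\nabla\eta=0$. The expression $\mathcal R_{ij}=-(Q\Gamma^k_{ij})\theta_k$ is a tensor, because the inhomogeneous term in the transformation law of $\Gamma$ is holomorphic in $(z,s)$. We have $\partial_iv^j=-\Gamma^k_{il}h^{l\bar j}\theta_k$, and $\Gamma$ vanishes on $\bar z=0$. Therefore
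$$(\nabla^r\Phi)_x=\partial_z^r\Phi_x,\qquad(\nabla^r\mathcal R)_x=\partial_z^{r+2}\beta_x\qquad(r\ge0).\tag{4}$$

Now let $\beta$ be any formal vector field with odd nilpotent coefficients, and let $\phi$ be any formal series in the variables $(z_v,\theta_v)$. Define the *model form* $M_\gamma(\phi,\beta)$ by the formula for $W_\gamma$ on $\mathbb C^3$, using the operators (3). The root is fixed at $z=\bar z=\psi=0$, and its variables $\theta_0$ are not integrated.

Here $e^{-tH_\beta}$ is defined by its finite Volterra series, and the integral is taken termwise. By invariance under $z\mapsto e^{i\alpha}z$, only finitely many Taylor coefficients contribute.

**Lemma 4.** *Under $t\mapsto\lambda t$ with $\lambda\to0$, the form $W_\gamma(\Phi)$ with its root fixed at $x$ has an asymptotic expansion in forms homogeneous of degrees $0,1,2,\dots$. The term of degree $0$ is $M_\gamma(\Phi_x,\beta_x)$.*

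*Proof.* Substitute $z\mapsto\sqrt\lambda\,z$ in the heat kernel expansion. This gives an expansion in $\sqrt\lambda$ whose terms are polynomials times the flat Gaussian, with Gaussian bounds on the remainders. It is a formal solution of the rescaled heat equation. By uniqueness of formal solutions [BGV, §2.5], it is the Volterra series obtained by Taylor expanding $H$ about $\Box$. Taylor expand $B$ and $\Phi$ as well.

The identities
$$e^{-t\Box}z^j=(z^j+t\partial_{\bar j})e^{-t\Box},\qquad e^{-t\Box}\bar z^j=(\bar z^j+t\partial_j)e^{-t\Box}$$
preserve weight. They express every Volterra term as a polynomial differential operator applied to the flat kernel
$$\text{const}\cdot t^{-3}e^{-|z-z'|^2/t}\,\delta^3(\theta-\theta')\,\delta^3(\psi-\psi'),$$
which has weight $0$.

Integration over the vertices also preserves weight. Indeed, in $N$ complex variables the Gaussian integral of $z^\alpha\bar z^{\alpha'}$ vanishes unless $|\alpha|=|\alpha'|$. In that case it has degree $|\alpha'|+N$ in $t$. The Berezin integral removes $N$ factors $\psi$. So a term of weight $b$ contributes a form homogeneous of degree $b$ in $t$.

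Finally, $\partial$ has weight $0$, while $tH+dt\,B$ and $\Phi$ have weight at least $0$. Their weight-zero parts are $tH_{\beta_x}+dt\,B_0$ and $\Phi_x$. ∎

**Lemma 5.** *(i) The contraction of $M_\gamma$ with $\sum_et_e\partial_{t_e}$ is zero.*

*(ii) $M_\gamma(\phi,\beta)$ is unchanged if an affine vector field is added to $\beta$.*

*Proof.* (i) Put $\Xi=\bar z^j\iota_j$. Then $[\Xi,H_\beta]=-B_0$ and $[\Xi,B_0]=[\Xi,\partial]=0$. So $\iota_{t\partial_t}+\Xi$ commutes with the edge operator $\partial\exp(-tH_\beta-dt\,B_0)$.

Since $\phi$ contains no $\psi$, the integrand is killed by $\sum_e\iota_{t_e\partial_{t_e}}+\sum_v\Xi_v$. At an integrated vertex, the Berezin integral kills the image of $\Xi_v$. At the root that image vanishes because $\bar z=0$.

(ii) Adding $(c^k+z^jb_j^k)\theta_k$ to $\beta$ adds $\iota_jb^k_j\partial_k$ to $H_\beta$. This is conjugation by $U=\exp(\bar z^k\iota_jb_j^k)$, which commutes with $\partial$ and $B_0$. The operator $U$ translates $\psi$ by a linear function of $\bar z$. It preserves the Berezin measure, the function $\phi$, and the root $\bar z=\psi=0$. ∎

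**Proposition 6.** *For every graph, $W_\gamma(\Phi)$ extends smoothly to $\Sigma_\gamma$, continuously in $\Phi$ and smoothly in parameters. Its restriction to the face of $I$ is obtained by replacing each connected component of $I$ by its model form. Its component of degree $E-1$ vanishes on that face if $I$ is disconnected.*

For a single manifold, a smooth extension of this kind was proved in [WY2].

*Proof.* Near an interior point of the face of $I$, treat the edges outside $I$ as part of the test function, and apply Lemma 4 to each component of $I$. A form $\alpha$ homogeneous of degree $b$ pulls back under $(r,t)\mapsto r^2t$ to
$$r^{2b}\Big(\alpha+2\frac{dr}r\wedge\iota_{\sum t_e\partial_{t_e}}\alpha\Big).$$
For $b\ge1$ this is smooth and vanishes at $r=0$. For $b=0$ it equals $\alpha$, by Lemma 5(i).

So $W_\gamma$ has no pole on the interior of any face. By Lemma 3 and continuity of Taylor coefficients, it has no pole at all.

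By Lemma 5(i), each model form has degree less than its number of edges. This gives the last assertion. ∎

Edges with $t_e\ge1$ can be treated as part of $\Phi$, and $R_{t_e}$ decays exponentially by Lemma 1. Hence $w_\Gamma$ and its parameter derivatives are integrable over $(0,\infty)^E$, locally uniformly in the parameters. In particular $F_{g,n}$ is well defined and smooth.

## 4. The anomalies vanish

Define the *flux* of a model form by
$$\operatorname{fl}M_\gamma=\int\delta\Big(1-\sum_et_e\Big)\sum_ej_e\;dt,$$
where $j_e$ is now computed in the model.

This integral converges absolutely. For $\beta=0$, apply Proposition 6 to a flat torus, choosing test functions that isolate each Taylor coefficient. For general $\beta$, Lemma 2 and Fubini's theorem give
$$\operatorname{fl}M_\gamma(\phi,\beta)=\sum_k\frac1{k!}\sum_{\gamma'}\operatorname{fl}M_{\gamma'}(\phi\otimes\beta^{\otimes k},0).\tag{5}$$
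Here $\gamma'$ runs over the ways of attaching $k$ new labelled legs at distinct interior points of the edges of $\gamma$.

Let $(g,n)\ne(0,3)$, and choose a root for each $\gamma\in\mathcal G_{g,n}$. Let $\Phi$ be a function of $n$ points, placed on the legs. Define the *anomaly*
$$\mathcal O_{g,n}(\Phi)=\sum_{\gamma\in\mathcal G_{g,n}}\frac1{|\operatorname{Aut}\gamma|}\operatorname{Tr}_x\operatorname{fl}M_\gamma(\Phi_x,\beta_x).$$

**Proposition 7.** *If $\Phi$ is admissible, then $\mathcal O_{g,n}(\Phi)=0$. This includes the case $n=0$.*

The proof needs one computation in flat space and one algebraic lemma.

### 4.1. Flat space

Let $\gamma\in\mathcal G_{g,m}$ have at least one edge. Put $e^{p_a\cdot z+\pi_a\cdot\theta}$ on leg $a$, where $p_a$ is even and $\pi_a$ is odd, and take $\beta=0$. By translation invariance, the flux is $e^{(\sum\pi_a)\cdot\theta_0}$ times a polynomial in $(p,\pi)$.

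Let $\sigma_\gamma$ be the restriction of this polynomial to $\sum p_a=\sum\pi_a=0$. On this locus the whole integrand is translation invariant, so $\sigma_\gamma$ does not depend on the root.

**Lemma 8.** *We have $\sigma_\gamma=0$ if $m\neq4$. We also have $\sigma_\gamma=0$ if $\gamma$ has a separating edge and $E>1$. Moreover, for some constant $c_g$,*
$$\sum_{\gamma\in\mathcal G_{g,4}}\frac{\sigma_\gamma}{|\operatorname{Aut}\gamma|}=c_g\det(p_1,p_2,p_3)^{2g}\sum_{a=1}^4\pi_a\cdot p_a.\tag{6}$$

*Proof.* Put $y=(\bar z-\bar z')/t$ and $dy=(\psi-\psi')/t-y\,dt/t$. The flat edge form is a constant times
$$\sum_jy^j\,\partial_{\theta_j}\delta^3(\theta-\theta')\;e^{-(z-z')\cdot y}\,dy^1dy^2dy^3.$$
It has degree $2$ in $\theta$ and degree $3$ in $(\psi,dt)$. Its polynomial factor has degree $4$ in $(\bar z,\psi)$.

Integration over the $V-1$ non-root vertices uses $3(V-1)$ of the $\psi$'s and as many $\theta$'s. So the resulting form has degree $3E-3(V-1)=3g$ in $dt$. A nonzero flux requires $3g=E-1$, which means $m=4$. This edge count is familiar from [W, LW].

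If $\gamma$ has a separating edge, the integral factors into that edge and its two sides. When $E>1$, at least two of the factors contain an edge. By Lemma 5(i) the form then has degree at most $E-2$, so its flux is zero.

Now let $m=4$, so that $V=2g+2$ and $E=3g+1$. Then $\sigma_\gamma$ has degree $3(V-1)-2E=1$ in $\pi$, and degree $4E-3(V-1)=6g+1$ in $p$. It is invariant under $SU(3)$, hence under $SL_3(\mathbb C)$.

Eliminate $p_4$ and $\pi_4$. By the first fundamental theorem of invariant theory, $SL_3$-invariants of vectors and covectors are generated by contractions and determinants. So the left side of (6) equals
$$\det(p_1,p_2,p_3)^{2g}\sum_{a,b\le3}c_{ab}\,\pi_a\cdot p_b .$$
It is invariant under permutations of the four legs, and these change the determinant only by a sign. Thus $(c_{ab})$ is an invariant bilinear form on the standard three-dimensional representation of $S_4$. By Schur's lemma it is a multiple of the standard form, which gives (6). ∎

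The factor $\pi_a\cdot p_a$ is, up to sign, the symbol of $\partial$ on leg $a$. So on $\partial$-closed inputs the flat anomaly is a total derivative. To transfer this to $X$, we need a primitive that does not involve the affine part of $\beta$, since that part is not a tensor.

### 4.2. A syzygy lemma

**Lemma 9.** *Let $\mathsf F$ be a free module over the polynomial ring in three variables, and let $\mathsf N_1,\dots,\mathsf N_4\subset\mathsf F$ be submodules. Let $P_1,P_2,P_3$ denote the three variables acting on $\mathsf F^{\otimes4}$ by the Leibniz rule, where tensor products are over $\mathbb C$. Put $\mathsf N=\mathsf N_1\otimes\dots\otimes\mathsf N_4$. Then*
$$\mathsf N\cap\sum_iP_i\mathsf F^{\otimes4}=\sum_iP_i\mathsf N .$$

*Proof.* The tensor product of the four complexes $\mathsf F\to\mathsf F/\mathsf N_a$ gives an exact sequence of $\mathbb C[P]$-modules
$$0\to\mathsf F^{\otimes4}/\mathsf N\to\mathsf C^1\to\mathsf C^2\to\mathsf C^3\to\mathsf C^4\to0 .$$
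Every summand of $\mathsf C^1,\mathsf C^2,\mathsf C^3$ has a tensor factor $\mathsf F$. Filtering by the polynomial degree in that factor shows that the summand is free over $\mathbb C[P]$. Hence
$$\operatorname{Tor}_1(\mathsf F^{\otimes4}/\mathsf N,\mathbb C)=\operatorname{Tor}_4(\mathsf C^4,\mathbb C)=0,$$
since $\mathbb C[P]$ has global dimension $3$. So $\mathsf N\otimes_{\mathbb C[P]}\mathbb C$ injects into $\mathsf F^{\otimes4}\otimes_{\mathbb C[P]}\mathbb C$. ∎

### 4.3. Proof of Proposition 7

Sum (5) over $\gamma\in\mathcal G_{g,n}$ with weights $1/|\operatorname{Aut}\gamma|$, and integrate over the root variables $\theta_0$. The result has the form
$$\sum_k\frac1{k!}\,\ell_k(\phi,\beta,\dots,\beta).$$
Here $\ell_k$ is an $SL_3$-invariant multilinear function of finite jets of $n+k$ formal polyvector fields. It is a sum of flat fluxes of graphs in $\mathcal G_{g,n+k}$, each with total weight $1/|\operatorname{Aut}|$. By Lemma 5(ii) and polarization, when its last $k$ arguments are vector fields, it does not depend on their affine parts.

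The form-degree count in Lemma 8 gives $\ell_k=0$ unless $n+k=4$. So assume $n+k=4$.

If $g=0$, then $n=4$ and every graph of $\mathcal G_{0,4}$ occurs. If $g\ge1$, every graph of $\mathcal G_{g,4}$ with at most one leg at each vertex occurs, as one sees by erasing its last $k$ legs. The other graphs have a separating edge, so they contribute zero to (6).

In both cases the symbol of $\ell_k$, modulo $P=\sum p_a$, is a constant times $\delta^3(\sum\pi_a)$ times (6).

Let $Z=\partial\big(\mathbb C[[z]][\theta]\big)$. By the formal Poincaré lemma, $\beta_x$ has values in $Z$, and $\Phi_x$ has values in $Z$ in each variable. The continuous dual $Z^\vee$ is a module over the constant-coefficient differential operators in $z$. The transpose of $\partial$ embeds it in the free module $\mathsf F=(\mathbb C[[z]][\theta])^\vee$.

For $a\le n$ put $\mathsf N_a=Z^\vee$. For $a>n$ let $\mathsf N_a\subset Z^\vee$ consist of the functionals on the $\theta$-degree one part of $Z$ that vanish on affine vector fields. This is a submodule.

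The restriction of $\ell_k$ to these inputs lies in $\mathsf N$. By (6) it also lies in $\sum P_i\mathsf F^{\otimes4}$. Lemma 9 gives
$$\ell_k=\sum_iP_iJ^i,\qquad J^i\in\mathsf N .$$
After averaging over $SU(3)$, we may assume that $J$ is $SL_3$-equivariant.

Substitute $\nabla^r\Phi$ and $\nabla^r\mathcal R$ for the Taylor coefficients in $J$. This defines a global vector field $\mathsf J^i$ on the fibre, with coefficients in $(0,*)$-forms. By (4), at every point $x$,
$$(\nabla_i\mathsf J^i)(x)=\ell_k(\Phi_x,\beta_x,\dots,\beta_x).$$
In volume coordinates $\Gamma^i_{ij}=0$, so $\nabla_i\mathsf J^i=\partial_i\mathsf J^i$. Its integral over the closed fibre is zero. ∎

## 5. The antiholomorphic derivative

**Proposition 10.** *Let $a_1,\dots,a_n\in\mathcal A^{1,1}$ satisfy $Qa_l=\partial a_l=0$, where $n=0$ is allowed. Then*
$$\partial_{\bar s}F_{g,n}(a_1,\dots,a_n)=\sum_{\Gamma\in\mathcal G_{g,n}}\frac1{|\operatorname{Aut}\Gamma|}\sum_e\int_{(0,\infty)^{E-1}}w_{\Gamma,e}\,dt,$$
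*where $w_{\Gamma,e}$ is $w_\Gamma$ with $R_{t_e}$ replaced by the kernel of $\kappa$.*

*Proof.* By (2) and $\operatorname{Tr}Q=\eta\,\partial_{\bar s}\operatorname{Tr}$, we have
$$\eta\,\partial_{\bar s}w_\Gamma=\sum_e\partial_{t_e}j_e .$$
Apply Stokes' theorem on the compact part of $\Sigma_\Gamma$ where all $t_e\le\tau$. By Proposition 6, the only short-time faces that contribute are those of connected subgraphs $\gamma$. On such a face $\gamma$ is replaced by its flux, and every other edge carries $R_{t_e}$.

A pair $(\Gamma,\gamma)$ amounts to two pieces of data. The first is the quotient $\Gamma/\gamma$, which has one distinguished vertex, of some valence $n'$. The second is a graph $\gamma\in\mathcal G_{g',n'}$ inserted at that vertex.

Fix $g'$, the quotient, and its times $t_e>0$, and sum over $\gamma$ with automorphism factors. The sum is a multiple of $\mathcal O_{g',n'}(\Phi)$. Each variable of $\Phi$ is the argument of some $a_l$ or one end of a kernel $R_{t_e}$, so $\Phi$ is admissible. By Proposition 7, the short-time faces contribute zero in total.

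Only the faces $t_e=\tau$ remain, and on these the edge $e$ carries $K_\tau$. Let $\tau\to\infty$, using Lemma 1 and the continuity in Proposition 6. ∎

**Proof of (A).** The Kähler cone is convex, and the Ricci-flat metric depends smoothly on its class. So any two Ricci-flat Kähler metrics on $X$ are joined by a smooth path of such metrics. Take $\mathcal X=X\times S$, with a metric depending only on $\operatorname{Re}s$.

The Hodge decomposition of cohomology is constant, so $\kappa=0$. Let $a_l\in A^{1,1}$ be $\bar\partial$-closed and independent of $s$. Then $\Pi a_l$ is killed by $Q$ and by $\partial$, and it restricts to the harmonic representative on each fibre. Proposition 10 gives $\partial_{\bar s}F_{g,n}=0$. Since $F_{g,n}$ depends only on $\operatorname{Re}s$, it is constant. ∎

## 6. The holomorphic derivative

From now on $H^1(X,\mathcal O)=0$, and the Kähler forms $\varpi_s$ lie in a constant class. Restrict to a holomorphic disc in $\mathcal M$, and put $\delta=\partial/\partial s|_{s=0}$. Rescale $\Omega$ by a holomorphic function of $s$ so that $D\Omega=0$ at $s=0$.

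**Lemma 11.** *The bigraded algebras $A(X_s)$ can be smoothly identified so that*
$$\delta\operatorname{Tr}=0,\qquad\delta\partial=0,\qquad\delta\bar\partial^*=0,\qquad\delta\bar\partial=L_\mu,\qquad\delta(a\lrcorner\Omega)=(\mu a)\lrcorner\Omega .$$
*Here $\mu\in A^{1,1}$ is the harmonic element corresponding to $\partial_s$.*

*Proof.* Choose a $(1,0)$ lift $Y$ of $\partial_s$ along $X_0$ such that $\mu=\bar\partial Y$ is harmonic. Choose a smooth trivialization of the family whose first-order velocities are $Y$ and $\bar Y$. Then
$$\delta\bar\Omega=0,\qquad\delta\Omega=\mu\lrcorner\Omega+f\Omega$$
for some function $f$. Both $\delta\Omega$ and $\mu\lrcorner\Omega$ are closed, so $f$ is constant. It is zero because $D\Omega=0$.

We claim that $\delta\varpi=0$. The form $\varpi\wedge\delta\Omega$ is a harmonic $5$-form, so it vanishes. Differentiating $\varpi\wedge\Omega=\varpi\wedge\bar\Omega=0$ now shows that $\delta\varpi$ has type $(1,1)$. It is exact, so $\delta\varpi=\partial\bar\partial\varphi$ for some function $\varphi$. Differentiating $\varpi^3=c(s)\,\Omega\wedge\bar\Omega$ shows that $\Delta\varphi$ is constant. Hence $\varphi$ is constant, which proves the claim.

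Identify $A(X_0)$ with $A(X_s)$ by projecting onto $T^{1,0}_s$ and $\Lambda^{0,1}_s$. These bundles are the kernel of $\bar\Omega_s$ and its annihilator, so they are stationary under $\delta$. Thus
$$\delta(a\lrcorner\Omega)=a\lrcorner\delta\Omega=(\mu a)\lrcorner\Omega.$$

The de Rham differential does not depend on $s$. Hence $\delta\partial+\delta\bar\partial=[\partial+\bar\partial,\mu]=L_\mu$. Comparing bidegrees gives $\delta\partial=0$ and $\delta\bar\partial=L_\mu$.

The operator $\Lambda$ is built from the inverse of $\varpi:T^{1,0}\to\Lambda^{0,1}$. So $\delta\Lambda=0$, and hence $\delta\bar\partial^*=0$.

Finally, $\mu\lrcorner$ is an even derivation of differential forms. So $\delta\operatorname{Tr}a=\int\mu\lrcorner\big((a\lrcorner\Omega)\wedge\Omega\big)$, which vanishes because there are no $(4,2)$-forms. ∎

**Proof of (B).** By Lemma 11, $\delta\Delta=[L_\mu,\bar\partial^*]$. Lemma 2 then gives
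$$\delta R_t=\int_{t_0+t_1=t}R_{t_0}\,\mu\,R_{t_1}.\tag{7}$$
Let $a\in A^{1,1}$ be harmonic at $s=0$, and let $a(s)$ be its harmonic projection on $X_s$. Then
$$\delta a(s)=-\Delta^{-1}(\delta\Delta)a=\int_0^\infty R_t(\mu a)\,dt.\tag{8}$$
So $\delta(a(s)\lrcorner\Omega)=(\mu a+\delta a(s))\lrcorner\Omega$, whose harmonic part has type $(1,2)$. This means that $D_sa(s)=0$ at $s=0$.

Therefore $D_sF_{g,n}$ is computed by applying $\delta$ to $F_{g,n}(a_1(s),\dots,a_n(s))$. The estimates of §3 justify differentiating under the integral and using Fubini's theorem. Formula (7) attaches a new leg $\mu$ to an edge, and (8) attaches it to an existing leg.

Every graph of $\mathcal G_{g,n+1}$ arises in exactly one such way up to isomorphism, as one sees by erasing its last leg. The orbit–stabilizer formula matches the automorphism factors. Hence
$$(D_sF_{g,n})(a_1,\dots,a_n)=F_{g,n+1}(a_1,\dots,a_n,\mu).$$

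It remains to treat $F_1$. Let $\hat p,\hat q$ be the degree operators on $A$, and put $\Theta(t)=\operatorname{Str}(\hat p\hat q\,e^{-t\Delta})$. We use cyclicity of the supertrace twice, first with $[\hat q,\bar\partial^*]=-\bar\partial^*$ and then with $[\hat p,\partial]=-\partial$:
$$\delta\Theta=-t\operatorname{Str}\big(\hat p\hat q\,[L_\mu,\bar\partial^*]e^{-t\Delta}\big)=-t\operatorname{Str}\big(\hat p\,L_\mu\bar\partial^*e^{-t\Delta}\big)=t\operatorname{Str}(\mu R_t).$$

Put $\zeta(u)=\operatorname{Str}(\hat p\hat q\,\Delta^{-u})$, with zero modes omitted. Each nonzero eigenspace of $\Delta$ is $\partial$-acyclic. So passing from $A^{p,q}$ to $\Omega^{3-p,q}$ does not change this weighted sum, and $F_1=\frac12\zeta'(0)$.

The function $\operatorname{Str}(\mu R_t)$ is $w_\Gamma$ for the unique graph $\Gamma\in\mathcal G_{1,1}$, which has two automorphisms. By Proposition 6 it is $O(t^{-1/2})$ as $t\to0$. Hence
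$$\delta\zeta(u)=\frac1{\Gamma(u)}\int_0^\infty t^u\operatorname{Str}(\mu R_t)\,dt$$
holds near $u=0$. It follows that
$$\delta F_1=\tfrac12\int_0^\infty\operatorname{Str}(\mu R_t)\,dt=F_{1,1}(\mu).\qquad∎$$

## 7. Proof of (C)

Apply Proposition 10 with $n=0$ along the $i$-th coordinate disc. Cutting the marked edge leaves either one graph in $\mathcal G_{g-1,2}$, or two graphs in $\mathcal G_{r,1}$ and $\mathcal G_{g-r,1}$. The two ends of the edge can be ordered in two ways. Therefore
$$\partial_{\bar i}F_g=\frac12\Big(F_{g-1,2}+\sum_{r=1}^{g-1}F_{r,1}\otimes F_{g-r,1}\Big)(\kappa).\tag{9}$$

The kernel of $\kappa$ is symmetric, harmonic in each variable, and of total bidegree $(2,2)$. There are no harmonic elements in $A^{0,1}$, $A^{1,0}$, $A^{0,2}$ or $A^{2,0}$. So
$$\kappa=\kappa^{jk}e_j\otimes e_k+1\otimes b+b\otimes1$$
for some harmonic $b\in A^{2,2}$.

The terms containing $1$ contribute nothing to (9). To see this, consider the vertex carrying the leg $1$. There are three cases.

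- It meets two distinct edges. This gives $R_tR_{t'}=0$, because $\partial^2=0$.
- It meets one edge and the leg $b$. This gives $R_tb=0$.
- It meets a loop. This gives $\operatorname{Str}R_t$, which vanishes for degree reasons.

It remains to compute $\kappa^{jk}$. Write $\langle\alpha,\alpha'\rangle=\int\alpha\wedge\alpha'$, $\chi_j=e_j\lrcorner\Omega$ and $N=\langle\Omega,\bar\Omega\rangle$. Then $|N|^{-2}=e^{2\mathcal K}$. The definitions of $G$ and $C$, together with Griffiths transversality, give
$$\langle\bar\chi_l,\chi_k\rangle=NG_{k\bar l},\qquad\langle\nabla^{\rm GM}_i\chi_l,\chi_m\rangle=-C_{ilm}.$$
Solving for $(\nabla_i^{\rm GM}\chi_l)^{1,2}$ and conjugating, we get
$$(\nabla^{\rm GM}_{\bar i}\bar\chi_l)^{2,1}=-\bar N^{-1}\,\overline{C_{ilm}}\,G^{j\bar m}\chi_j .$$

Define $b_l\in A^{2,2}$ by $b_l\lrcorner\Omega=\bar\chi_l$. Applying the derivation $e_k\lrcorner$ to $\bar\chi_l\wedge\Omega=0$ gives
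$$\operatorname{Tr}(e_kb_l)=-\langle\bar\chi_l,\chi_k\rangle=-NG_{k\bar l}.$$
Thus $\kappa b_l=-NG_{k\bar l}\,\kappa^{jk}e_j$. By Lemma 1, $(\kappa b_l)\lrcorner\Omega$ represents $(\nabla^{\rm GM}_{\bar i}\bar\chi_l)^{2,1}$. Comparing the two expressions,
$$\kappa^{jk}=e^{2\mathcal K}G^{j\bar m}G^{k\bar l}\,\overline{C_{ilm}}=\bar C_{\bar i}^{\,jk}.$$

By (B), for all $r\ge1$ we have $F_{r,1}(e_j)=D_jF_r$ and $F_{r,2}(e_j,e_k)=D_jD_kF_r$. Substituting these into (9) proves (C). ∎

## References

- [AS] S. Axelrod, I. M. Singer, *Chern–Simons perturbation theory II*, J. Differential Geom. 39 (1994).
- [BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994).
- [BGV] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer.
- [CGL] H.-L. Chang, S. Guo, J. Li, *BCOV's Feynman rule of quintic 3-folds*, arXiv:1810.00394.
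- [CL] K. Costello, S. Li, *Quantum BCOV theory on Calabi–Yau manifolds and the higher genus B-model*, arXiv:1201.4501.
- [DK] D. DeTurck, J. Kazdan, *Some regularity theorems in Riemannian geometry*, Ann. Sci. École Norm. Sup. 14 (1981).
- [FLY] H. Fang, Z. Lu, K.-I. Yoshikawa, *Analytic torsion for Calabi–Yau threefolds*, J. Differential Geom. 80 (2008).
- [Ge] E. Getzler, *A short proof of the local Atiyah–Singer index theorem*, Topology 25 (1986).
- [GJR] S. Guo, F. Janda, Y. Ruan, *Structure of higher genus Gromov–Witten invariants of quintic 3-folds*, arXiv:1812.11908.
- [Ka] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compositio Math. 115 (1999).
- [Li] S. Li, *Vertex algebras and quantum master equation*, J. Differential Geom. 123 (2023).
- [LW] S. Li, M. Wang, *On the exact quantization of BCOV theory on Calabi–Yau manifolds*, arXiv:2610.21927.
- [ST] Y. Shen, J. Tu, *B-model categorical enumerative invariants and holomorphic anomaly equations*, arXiv:2606.07960.
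- [W] M. Wang, *Feynman graph integrals on $\mathbb C^d$*, Comm. Math. Phys. 406 (2025).
- [WY1] M. Wang, J. Yan, *Feynman graph integrals on Kähler manifolds*, arXiv:2507.09170.
- [WY2] M. Wang, J. Yan, *Renormalizations in holomorphic field theories on Kähler manifolds*, arXiv:2608.00546.
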